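\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}\newtheorem{definition}{Definition}
\newcommand{\E}{\mathscr E}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\pp}{\mathbf p}
\newcommand{\qq}{\mathbf q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\title{Strict minimality of the energy is necessary and sufficient for stability in nonlinear elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The stability of an elastic equilibrium is usually decided by asking whether it minimises the potential energy. We show that this static test agrees exactly with the dynamics, for bodies of any dimension whose stored energy is analytic, grows polynomially and satisfies a G\aa rding inequality. This includes analytic, strongly quasiconvex materials of polynomial growth with prescribed boundary displacement. A smooth strict local minimiser is Lyapunov stable in the energy norm. Near any other smooth equilibrium there are arbitrarily small smooth perturbations from which every admissible motion, with or without shocks, travels a fixed distance in $L^2$. The second variation may have a kernel of any dimension, the equilibrium need not be isolated, and no well-posedness is assumed.
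\end{abstract}

\section{Introduction}

Most of the theory of elastic stability consists of methods for deciding whether an equilibrium is a local minimiser of the energy. For a family of one-dimensional functionals, Lessinnes and Goriely~\cite{LG} showed that the sign of the second variation can often be read from the phase plane (see also~\cite{Qu}). Following custom, they call an equilibrium unstable when it is not a minimiser, and they set aside the case of a semidefinite second variation. Behind this custom lies a basic question. If an equilibrium is not a strict minimiser, does the body actually move away from it?

With finitely many degrees of freedom, this is Lyapunov's problem of inverting the Lagrange--Dirichlet theorem. The answer is negative for smooth potentials. For analytic potentials, after a long series of partial results~\cite{LP,KF,Pa,BP}, the problem was settled very recently. Yuan~\cite{Yu} constructs motions asymptotic to any critical point that is not a minimum, for Euclidean kinetic energy, and~\cite{Res} obtains the full converse in every finite dimension, including non-strict minima.

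For a continuum, the justification of the energy criterion is a classical problem~\cite{Ko,KW}, and dynamic stability and instability appear in Ball's list of open problems~\cite{Ba}. The equations of elastodynamics are quasilinear, smooth solutions develop shocks, and in several dimensions there is no theory of existence or uniqueness for weak solutions. The energy is in general not twice differentiable on the energy space, and stability can depend on the norm. The known results mainly concern sufficiency. A potential well implies stability~\cite{BM}, and a positive definite second variation together with quasiconvexity gives a strong local minimum~\cite{GM}. The instability results we know for degenerate continua, such as~\cite{CP}, concern semilinear equations with a one-dimensional degeneracy. The finite-dimensional theorems do not apply, because there is no invariant manifold available to which the weak solutions could be reduced.

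Here we prove that the criterion is exact for analytic stored energies. Sufficiency follows from a potential well. The main result is necessity, which we establish for all weak solutions that do not create energy.

The proof has three parts. We construct a formal path along which the body leaves the equilibrium. We then build a Lipschitz velocity field around this path which is adapted to the singularities of the energy. Finally, a relative energy forces every motion to follow the path. Several ideas are borrowed: Koiter's reduction~\cite{Ko}; formal asymptotic motions~\cite{KF}; the use of very accurate approximate solutions to overcome the growth of errors~\cite{Gr}; slow motion in a stiff valley~\cite{RU}; Lipschitz fields tangent to singular sets~\cite{Mo}; and the relative energy method~\cite{Da}, combined with quasiconvexity as in~\cite{KS}. We do not use~\cite{Yu,Res}, and we claim no priority over them in finite dimension.

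We first state the problem and the result, and treat the cases decided by the second variation. We then describe the strategy for the degenerate cases and carry out its three parts. We end with applications, including the functionals of~\cite{LG}.

\section{Problem statement, definitions and summary of main results}

Let $\Omega\subset\R^d$ be a bounded domain with smooth boundary. The state $u:\Omega\to\R^m$ is prescribed on a union $\partial_D\Omega$ of components of $\partial\Omega$, possibly empty, and is free on the others. The energy and the equation of motion are
\begin{equation}\label{energy}
\E[u]=\int_\Omega W(x,u,\nabla u)\,dx,\qquad \varrho\,\ddot u=\operatorname{div}W_{\nabla u}-W_u .
\end{equation}
The density $\varrho$ is smooth and positive on $\overline\Omega$, and a dot denotes the derivative in time $\tau$. Dead loads are included in $W$. We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the inner product and norm of $L^2(\varrho\,dx)$.

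Fix $p\ge2$. Let $\mathcal X\subset W^{1,p}(\Omega)$ and $\mathcal C\subset C^1(\overline\Omega)$ consist of the functions vanishing on $\partial_D\Omega$. We consider a smooth equilibrium and subtract it from $u$, so that it becomes $u=0$. Thus $d\E[0]=0$, and we may take $\E[0]=0$. With $\zeta=(u,\nabla u)$, put
\[
\D[u]=\int_\Omega\big(|\zeta|^2+|\zeta|^p\big)\,dx .
\]
We assume the following, for some constants $c,C,r_0>0$.
\begin{itemize}
\item[(H1)] $W$ and $W_\zeta$ are continuous, and $|W|+|W_\zeta|\le C(1+|\zeta|)^p$.
\item[(H2)] $W$ extends to complex $\zeta$ with $|\zeta|<r_0$ as a function that is smooth in $(x,\zeta)$, up to $\partial\Omega$, and holomorphic in $\zeta$.
\item[(H3)] $\E[u]\ge c\,\D[u]-C\|u\|^2$ for all $u\in\mathcal X$ with $\|u\|\le r_0$.
\end{itemize}
The G\aa rding inequality (H3) says that a stiff enough elastic foundation would stabilise the body. It excludes instabilities of the material, but allows any finite number of buckling modes. Appendix~\ref{appA} derives it from strong quasiconvexity when $\partial_D\Omega=\partial\Omega$, and from strong convexity for all our boundary conditions.

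The equilibrium is a \emph{strict local minimiser} if $\E[u]>0$ for all $u\in\mathcal C\setminus\{0\}$ of sufficiently small $C^1$ norm.

\begin{definition}\label{defmotion}
A function $u\in C([0,T];L^2)$ is a \emph{motion} with data $(u^0,v^0)\in\mathcal X\times L^2$ if $u(0)=u^0$ and $u$ is the uniform limit of a sequence $u_j$, bounded in $L^\infty(0,T;\mathcal X)\cap W^{1,\infty}(0,T;L^2)$, such that for almost every $\tau$
\begin{align}
&\tfrac12\|\dot u_j\|^2+\E[u_j]\le\tfrac12\|v^0\|^2+\E[u^0]+o(1),\label{M1}\\
&\ip{\dot u_j-v^0}{\varphi}+\int_0^\tau d\E[u_j]\varphi=o(1)\qquad\text{for each }\varphi\in\mathcal C.\label{M2}
\end{align}
Here $o(1)\to0$ as $j\to\infty$, uniformly in $\tau$.
\end{definition}

Every weak solution that satisfies the energy inequality is a motion: take $u_j=u$. The limits are admitted so that motions exist for all small data, at least until $\|u\|$ reaches $r_0/2$ (Appendix~\ref{appA}).

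\begin{theorem}\label{main}
Assume (H1)--(H3).
\begin{itemize}
\item[(a)] Suppose that $0$ is a strict local minimiser. For every $r>0$ there is $r'>0$ such that every motion with $\|u^0\|_{W^{1,p}}+\|v^0\|\le r'$ satisfies $\|u\|_{W^{1,p}}+\|\dot u\|\le r$ for almost every $\tau$.
\item[(b)] Suppose that $0$ is not a strict local minimiser, and fix an integer $k_0$. There is $r_*>0$ with the following property. There are data $(u^0,v^0)$ of arbitrarily small $C^{k_0}\times C^{k_0}$ norm, and for each of them a time $T$, such that every motion on $[0,T]$ with these data satisfies $\max_{[0,T]}\|u\|\ge r_*$.
\end{itemize}
\end{theorem}

In (b) the perturbation is small in a strong norm and its effect is large in a weak one. The instability is therefore not an artefact of the choice of norm or of the solution concept. Table~\ref{tab} lists the cases in terms of the reduced energy $U$, an analytic function of finitely many variables defined in the next section.

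\begin{table}[h]
\centering
\begin{tabular}{|l|l|c|}
\hline
Second variation & Reduced energy near $0$ & Dynamics\\ \hline\hline
positive definite & & stable\\ \hline
semidefinite & strict minimum & stable\\
 & takes negative values (Case A) & unstable\\
 & non-strict minimum (Case B) & unstable\\ \hline
indefinite & & unstable\\ \hline
\end{tabular}
\caption{The cases of Theorem~\ref{main}.}\label{tab}
\end{table}

\section{The second variation}

Let $Q=d^2\E[0]$, defined on the space $H^1_D$ of $H^1$ functions vanishing on $\partial_D\Omega$. Applying (H3) to $s\varphi$ and letting $s\to0$ shows that $Q+2C\ip{\cdot}{\cdot}$ is coercive. Hence $Q$ has discrete spectrum and smooth eigenfunctions, and the usual elliptic regularity holds~\cite[Chapter 4]{Mc}.

Let $K$ be the finite-dimensional span of the eigenfunctions with eigenvalue $\le0$, and $\Pi$ the orthogonal projection onto $K$. For $y\in K$ we write $|y|=\|y\|$. The \emph{relative energy} is
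\[
\E[u|H]=\E[u]-\E[H]-d\E[H](u-H).
\]

\begin{lemma}\label{coer}
There is $r_1>0$ such that, for $H\in\mathcal C$ with $\|H\|_{C^1}\le r_1$, $\varphi\in\mathcal X$ and $v\in\mathcal C$,
\begin{equation}\label{flux}
\big|d\E[H+\varphi]v-d\E[H]v-d^2\E[H](\varphi,v)\big|\le C\|v\|_{C^1}\D[\varphi].
\end{equation}
If moreover $\varphi\perp K$ and $\|\varphi\|\le r_1$, then
\begin{equation}\label{coercive}
\E[H+\varphi|H]\ge c\,\D[\varphi].
\end{equation}
\end{lemma}
\begin{proof}
Estimate the integrands by Taylor's formula where $|(\varphi,\nabla\varphi)|\le r_0/2$, and by (H1) elsewhere. This gives~\eqref{flux}, and also
\begin{equation}\label{shift}
\big|\E[H+\varphi|H]-\E[\varphi]\big|\le C\|H\|_{C^1}\D[\varphi].
\end{equation}
It is therefore enough to prove~\eqref{coercive} for $H=0$.

If it fails, there are $\varphi_j\perp K$ with $\alpha_j=\|\varphi_j\|\to0$ and $\E[\varphi_j]<\D[\varphi_j]/j$. By (H3), $\D[\varphi_j]\le C\alpha_j^2$. Along a subsequence, $\varphi_j/\alpha_j$ converges weakly in $H^1$ and strongly in $L^2$ to some $\chi\perp K$ with $\|\chi\|=1$. Take $\tilde\chi\in\mathcal C$, put $H_j=\alpha_j\tilde\chi$, and write
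\[
\E[\varphi_j]=\E[H_j]+d\E[H_j](\varphi_j-H_j)+\E[\varphi_j|H_j].
\]
By~\eqref{shift} and (H3), the last term is at least $-C\|\varphi_j-H_j\|^2-o(\alpha_j^2)$. Dividing by $\alpha_j^2$, we obtain
\[
0\ge\tfrac12Q(\tilde\chi,\tilde\chi)+Q(\tilde\chi,\chi-\tilde\chi)-C\|\chi-\tilde\chi\|^2 .
\]
Letting $\tilde\chi\to\chi$ in $H^1$ gives $Q(\chi,\chi)\le0$. This contradicts $\chi\perp K$.
\end{proof}

Fix $k>k_0+1+d/2$ and let $\mathcal Y=H^{k+1}\cap H^1_D$, which is compactly contained in $\mathcal C$. By (H2), $d\E$ is analytic from a neighbourhood of $0$ in $\mathcal Y$ to the space of functionals $\varphi\mapsto\int(F_0\cdot\varphi+F_1\cdot\nabla\varphi)$ with $F_0,F_1\in H^k$. By elliptic regularity, $Q$ is an isomorphism from $\mathcal Y\cap K^\perp$ onto the restrictions of these functionals to $K^\perp$.

The implicit function theorem thus gives an analytic map $h(y,f)\in\mathcal Y$, for small $y\in K$ and $f\in\mathcal Y\cap K^\perp$, such that
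\begin{equation}\label{defh}
\Pi h=y,\qquad d\E[h]\varphi+\ip f\varphi=0\quad\text{for }\varphi\perp K.
\end{equation}
It satisfies $h-y=O(|y|^2+\|f\|_{\mathcal Y})$. The \emph{reduced energy} is $U(y)=\E[h(y,0)]$. We also need
\[
B_\epsilon(y,f)=\epsilon^{-1}\Big(\E[h(y,\epsilon f)]+\ip{\epsilon f}{h(y,\epsilon f)}-U(y)\Big).
\]
Two consequences of~\eqref{defh} will be used. First, $\E[h(y,f)]-U(y)$ vanishes to second order at $f=0$. Hence $B_\epsilon$ is analytic up to $\epsilon=0$, and
\[
B_\epsilon(y,f)=\ip{f}{h(y,0)-y}+O(\epsilon\|f\|_{\mathcal Y}^2).
\]
Second, with $\kappa=1/\epsilon$,
\begin{equation}\label{force}
\kappa\,d\E[h(y,\epsilon f)]=\ip{g-f}{\cdot},\qquad g=\kappa\nabla U(y)+\nabla_yB_\epsilon(y,f)\in K.
\end{equation}

Applying~\eqref{coercive} with $H=h(\Pi u,0)$, we find $r_2>0$ such that
\begin{equation}\label{well}
\E[u]\ge U(\Pi u)+c\,\D[u-h(\Pi u,0)]\qquad\text{for }u\in\mathcal X,\ \|u\|\le r_2 .
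\end{equation}
Thus $0$ is a strict local minimiser if and only if $U$ has a strict local minimum at $0$.

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Decrease $r_2$ so that $U(y)>0$ for $0<|y|\le r_2$. By~\eqref{well}, $\E\ge0$ on the ball $\|u\|\le r_2$, and in this ball $\E[u]\to0$ forces $u\to0$ in $\mathcal X$. In particular $\E$ has a positive lower bound on the shell $r_2/2\le\|u\|\le r_2$. The $u_j$ are continuous in $L^2$, so by~\eqref{M1} they cannot cross this shell when the data are small. Then~\eqref{M1} bounds $\|u_j\|_{W^{1,p}}+\|\dot u_j\|$ as required, and the bound passes to the weak limit.
\end{proof}

\begin{proposition}\label{negative}
The conclusion of Theorem~\ref{main}(b) holds if $Q$ has a negative eigenvalue.
\end{proposition}
\begin{proof}
Let $-s^2$ be the lowest eigenvalue, with unit eigenfunction $e$. Take $u^0=\alpha e$ and $v^0=0$, with $\alpha>0$ small, so that the energy is negative. Suppose that $\|u\|<r_2$. By~\eqref{M1} and~\eqref{well}, $\D[u_j]\le C|\Pi u_j|^2$ for large $j$. By~\eqref{M2} and~\eqref{flux}, $y=\Pi u$ satisfies $|\ddot y+Qy|\le C|y|^2$, with $y(0)=\alpha e$ and $\dot y(0)=0$. As long as $|y|\le2\alpha e^{s\tau}$, Duhamel's formula gives
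\[
|y-\alpha\cosh(s\tau)e|\le C_1\alpha^2e^{2s\tau}.
\]
By continuity this persists until $\alpha e^{s\tau}=1/(4C_1)$. At that time $|y|\ge1/(16C_1)$.
\end{proof}

From now on $Q\ge0$. Then $K=\ker Q$ and $U=O(|y|^3)$, and only Cases A and B of Table~\ref{tab} remain.

\section{A formal strategy}

We look for a path $u=\Gamma(t)$ that leaves the equilibrium, parametrised by $t=|\Pi\Gamma|$. Put $\delta=t\,d/dt$. If the path is travelled with $\dot t=\sqrt\omega\,t$, its acceleration is $\omega\,\delta^2\Gamma+\frac12\delta\omega\,\delta\Gamma$. In Case A the path will be a solution of zero energy. In Case B it will be the limit of very slow solutions that glide along the set of minimisers.

We only construct $\Gamma$ as a formal series. This is enough, because we shall prove that errors grow at most like a fixed power of $t$, whereas a truncated series can be made accurate to any power.

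Let $\LL$ be the Levi-Civita field. Its elements are real series $x=\sum x_\alpha t^\alpha$ with rational exponents and finitely many terms below any given exponent. We write $\ord x$ for the least exponent, and $x=O(t^\beta)$ for $\ord x\ge\beta$. The field is ordered by making $t$ a positive infinitesimal, and it is complete. Series with coefficients in $\mathcal Y$ are defined in the same way. Analytic maps act on series of positive order through Taylor's formula.

We call a set or map \emph{definable} if it is globally subanalytic. An example is the restriction of $U$ to a small closed ball. We use cell decomposition, dimension and definable choice as in~\cite{vdD}. The germs at $0^+$ of definable functions are the convergent Puiseux series, and they form a dense subfield $\mathbb P$ of $\LL$. By~\cite{DMM}, $\R\subset\mathbb P\subset\LL$ are elementary extensions of the real field with restricted analytic functions. So definable sets and maps extend to $\mathbb P$ and $\LL$, and first-order statements about them have the same truth value in each field. This has three consequences.
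\begin{itemize}
\item[(F1)] \emph{A subset of $\LL$, definable with parameters, which contains all infinitely large positive elements, contains a real number.} Indeed, it is a finite union of points and intervals, and the left end of the last interval cannot be infinitely large and positive.
\item[(F2)] \emph{If a definable set contains $(t,x)$ with $x\in\LL^n$, then for every $M$ it contains a point $(t,\tilde x)$ with $\tilde x\in\mathbb P^n$ and $\tilde x-x=O(t^M)$.} To see this, choose $x'\in\mathbb P^n$ with $|x'-x|<t^M$. The statement that the set has a point $(t,\tilde x)$ with $|\tilde x-x'|<t^M$ is true in $\LL$, hence in $\mathbb P$. The real points $(t,\tilde x(t))$ then lie in the set for small $t>0$.
\item[(F3)] \emph{We have $\ord\delta x\ge\ord x$, and $\delta(G(x))=DG(x)\,\delta x$ if $G$ is definable and $C^1$ on an open set containing $x$.} The chain rule holds in $\mathbb P$, and extends to $\LL$ by density and continuity.
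\end{itemize}

\section{The escape path}

Put $S=K$ in Case A and $S=\{U=0\}$ in Case B. The slice $S_t=\{y\in S:|y|=t\}$ is non-empty for small $t$. Let $\gamma_0(t)$ be a definable minimiser of $U$ on $S_t$. In Case A, $U(\gamma_0)\sim-c_0t^\mu$ with $c_0>0$ and $\mu\ge3$ rational. We set
\[
\begin{array}{llll}
\text{Case A:}&\bar\epsilon=1,&&\omega_0=2c_0t^{\mu-2},\\
\text{Case B:}&\bar\epsilon=0,&\mu=0,&\omega_0=t^{-2}.
\end{array}
\]
Choose $\eta\in(0,1)$ such that $\gamma_0=te+O(t^{1+\eta})$ for a unit vector $e$ and, in Case A, $-2U(\gamma_0)=\omega_0t^2(1+O(t^\eta))$. The polynomial
\[
P(\beta)=\beta\,(\beta-1+\mu/2)
\]
is strictly increasing for $\beta\ge1$. In the rest of this section all points have coordinates in $\LL$.

Let $\Sigma_\lambda$ be the closed definable set of pairs $\pp=(\gamma,N)\in S_t\times K$ such that
\begin{equation}\label{contact}
\frac{U(y)-U(\gamma)}{\omega_0}+\ip N{y-\gamma}+\frac\lambda2|y-\gamma|^2\ge0\qquad\text{for all }y\in S_t .
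\end{equation}
It increases with $\lambda$. Adding two such inequalities shows that, for $\pp\in\Sigma_\lambda$ and $\pp'\in\Sigma_{\lambda'}$,
\begin{equation}\label{mono}
\ip{N'-N}{\gamma'-\gamma}\le\tfrac12(\lambda+\lambda')|\gamma'-\gamma|^2 .
\end{equation}
On the sphere, $\ip\gamma{y-\gamma}=-\frac12|y-\gamma|^2$. Hence $\pp_0=(\gamma_0,P(1)\gamma_0)$ lies in $\Sigma_{P(1)}$. We call a pair \emph{admissible} if it lies in $\Sigma_\lambda$ for some real $\lambda$ and equals $\pp_0+O(t^{1+\eta})$.

Given $\gamma$, we determine the path $\Gamma$, the speed and the acceleration $n$ from
\begin{equation}\label{system}
\begin{gathered}
\Gamma=h(\gamma,\bar\epsilon f),\qquad n=\omega\,\delta^2\Gamma+\tfrac12\delta\omega\,\delta\Gamma,\qquad f=n-\Pi n,\\
\omega\|\delta\Gamma\|^2=-2\E[\Gamma]\ \ \text{(Case A)},\qquad \omega\|\delta\Gamma\|^2=1\ \ \text{(Case B)}.
\end{gathered}
\end{equation}
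The inertial force felt by the reduced variable is
\begin{equation}\label{nu}
\nu=\Pi n+\nabla_yB_{\bar\epsilon}(\gamma,f),\qquad\text{and we put}\quad\N(\gamma)=\nu/\omega_0 .
\end{equation}

\begin{lemma}\label{incr}
If $(\gamma,N)$ is admissible, then~\eqref{system} has a unique solution with $f=O(\omega_0t^2)$. It satisfies $\omega=\omega_0(1+O(t^\eta))$ and $\N(\gamma)=P(1)te+O(t^{1+\eta})$. If $(\gamma',N')$ is also admissible and $\gamma'-\gamma=O(t^\beta)$ with $\beta\ge1+\eta$, then
\begin{equation}\label{linear}
\N(\gamma')-\N(\gamma)=P(\delta)(\gamma'-\gamma)+O(t^{\beta+\eta}).
\end{equation}
\end{lemma}
\begin{proof}
Since $N=P(1)\gamma+O(t^{1+\eta})$ and both points lie on the sphere, $\ip N{\gamma'-\gamma}=O(t^{\beta+1+\eta})$. The same holds for $N'$. Using~\eqref{contact} at both pairs, we obtain
\[
U(\gamma')-U(\gamma)=O(\omega_0t^{\beta+1+\eta}).
\]
Taking $\gamma'=\gamma_0$ shows that $-2U(\gamma)=\omega_0t^2(1+O(t^\eta))$ in Case A. Next, $\ip\gamma{\delta\gamma}=t^2$ gives $|\delta\gamma|^2=t^2+|\delta\gamma-\gamma|^2$, where $\delta\gamma-\gamma=O(t^{1+\eta})$. Hence
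\[
|\delta\gamma'|^2-|\delta\gamma|^2=O(t^{\beta+1+\eta}).
\]

Let $f=O(\omega_0t^2)$ be any series with coefficients orthogonal to $K$. Define $\Gamma$ and $\omega$ by~\eqref{system}, and put $q=\Gamma-\gamma=O(t^2)$. Then $\|\delta\Gamma\|^2=|\delta\gamma|^2+\|\delta q\|^2$, and $\E[\Gamma]-U(\gamma)$ vanishes to second order in $\bar\epsilon f$. So $\omega=\omega_0(1+O(t^\eta))$. The system reduces to the fixed point equation
\[
f=\Theta(\gamma,f):=\omega\,\delta^2q+\tfrac12\delta\omega\,\delta q,
\]
and $\Theta=O(\omega_0t^2)$.

In Case B, $\Theta$ does not depend on $f$. In Case A, a change $O(t^b)$ in $f$ changes $q$ by $O(t^b)$ and $\omega$ by $O(\omega_0t^b)$. It therefore changes $\Theta$ by $O(\omega_0t^b)=O(t^{b+1})$. So there is a unique fixed point.

Replacing $\gamma$ by $\gamma'$ at fixed $f$ changes $q$ by $O(t^{\beta+1})$, $\omega$ by $O(\omega_0t^{\beta-1+\eta})$ and $\Theta$ by $O(\omega_0t^{\beta+1})$. Hence the fixed point changes by $O(\omega_0t^{\beta+1})$, and the total change of $\omega$ is $O(\omega_0t^{\beta-1+\eta})$. The term $\nabla_yB_{\bar\epsilon}$ is $O(\omega_0t^3)$ and changes by $O(\omega_0t^{\beta+2})$. The claims now follow from $\Pi n=\omega\,\delta^2\gamma+\frac12\delta\omega\,\delta\gamma$ and $\frac12\delta\omega=\omega_0(\mu/2-1+O(t^\eta))$.
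\end{proof}

The aim of this section is the following result.

\begin{proposition}\label{path}
There is an admissible pair $(\gamma,N)$ with $\N(\gamma)=N$. It satisfies
\begin{equation}\label{tangent}
\delta\big(U(\gamma)\big)+\ip\nu{\delta\gamma}=0 .
\end{equation}
\end{proposition}

The \emph{accuracy} of an admissible pair is $b(\pp)=\ord(\N(\gamma)-N)\ge1+\eta$. We call $\pp$ an \emph{approximate solution} if it lies in $\Sigma_\lambda$ for some real $\lambda<P(b(\pp))$. For instance, $\pp_0$ is one. An approximate solution $\pp'$ \emph{continues} $\pp$ if $\pp'-\pp=O(t^{b(\pp)})$ and $b(\pp')>b(\pp)$. This relation is transitive. In the next two lemmas, $\pp_j=(\gamma_j,N_j)$ are approximate solutions and $b_j=b(\pp_j)$.

\begin{lemma}\label{step}
Suppose that $b_j$ is non-decreasing with finite limit $\beta$, and that some pair $\pp^\circ=(\gamma^\circ,N^\circ)$ satisfies $\pp^\circ-\pp_j=O(t^{b_j})$ for all $j$. Then some approximate solution $\pp'$ with $b(\pp')>\beta$ continues every $\pp_j$. In particular, taking a constant sequence, every approximate solution of finite accuracy has a continuation.
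\end{lemma}
\begin{proof}
Fix $i$ with $b_i+\eta>\beta$, and put $\tilde N=\N(\gamma_i)+P(\delta)(\gamma^\circ-\gamma_i)$. By~\eqref{linear}, $\tilde N-N_j=O(t^{b_j})$ for $j\ge i$. Let $\lambda=P(\beta)$, and let $\gamma'$ minimise
\[
y\mapsto U(y)/\omega_0+\ip{\tilde N}y+\tfrac\lambda2|y-\gamma^\circ|^2\qquad\text{on }S_t .
\]
Put $N'=\tilde N+\lambda(\gamma'-\gamma^\circ)$. Minimality says exactly that $\pp'=(\gamma',N')\in\Sigma_\lambda$.

For $j\ge i$ we have $N'-N_j=\lambda(\gamma'-\gamma_j)+O(t^{b_j})$, and $\pp_j\in\Sigma_{\lambda_j}$ with $\lambda_j<\lambda$. So~\eqref{mono} gives
\[
\tfrac12(\lambda-\lambda_j)|\gamma'-\gamma_j|^2\le O(t^{b_j})\,|\gamma'-\gamma_j| .
\]
Hence $\pp'-\pp_j=O(t^{b_j})$ for $j\ge i$, and so for all $j$. It follows that $\pp'$ is admissible and $\gamma'-\gamma^\circ=O(t^\beta)$. By~\eqref{linear} again,
\[
\N(\gamma')-N'=\big(P(\delta)-P(\beta)\big)(\gamma'-\gamma^\circ)+O(t^{b_i+\eta}).
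\]
The operator $P(\delta)-P(\beta)$ annihilates $t^\beta$. Therefore $b(\pp')>\beta$, and $\lambda<P(b(\pp'))$.
\end{proof}

Repeating this step could produce accuracies that accumulate at a finite value. The next lemma allows us to pass such a value.

\begin{lemma}\label{limit}
If each $\pp_{j+1}$ continues $\pp_j$ and $b_j\to\beta<\infty$, then a pair $\pp^\circ$ as in Lemma~\ref{step} exists.
\end{lemma}
\begin{proof}
All the $\pp_j$ lie in $\Sigma_\lambda$ with $\lambda=P(\beta)$. Lemma~\ref{flat} of Appendix~\ref{appB} gives a pair $\qq$ and a real linear subspace $T\subset K\times K$ such that $\dist(\pp_j-\qq,T)=O(t^{b_j})$ for large $j$. Every vector of $T$ is the constant term of a tangent vector to a manifold contained in $\Sigma_\lambda$. By~\eqref{mono}, $\ip{v'}v\le\lambda|v|^2$ for all $(v,v')\in T$.

Consequently the linear map $v\mapsto(v,sv)\bmod T$ is injective for $s>\lambda$. It depends polynomially on $s$, so it is injective for all but finitely many real $s$.

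Fix $i$ with $b_i+\eta>\beta$. By~\eqref{linear}, for $j\ge i$,
\[
N_j=P(\delta)\gamma_j+\chi+O(t^{b_j}),\qquad \chi=\N(\gamma_i)-P(\delta)\gamma_i .
\]
Let $1\le\alpha<b_j$ be an exponent that occurs neither in $\qq$ nor in $\chi$. The coefficient $v$ of $t^\alpha$ in $\gamma_j$ satisfies $(v,P(\alpha)v)\in T$. So $v=0$, apart from finitely many values of $\alpha$.

Thus, for large $j$, the exponents of $\pp_j$ below $b_j$ belong to a finite set independent of $j$. Each coefficient with exponent below $\beta$ is eventually constant in $j$. These limiting coefficients define a finite sum $\pp^\circ$ with the required property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{path}]
Start from $\pp_0$, and stop if infinite accuracy is reached. Otherwise let $b_j^*$ be the supremum of the accuracies of the continuations of $\pp_j$. Choose a continuation $\pp_{j+1}$ with
\[
b_{j+1}\ge\min\big(j,\ b_j^*-1/(j+1)\big).
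\]
If $b_j\to\beta<\infty$, Lemmas~\ref{step} and~\ref{limit} give $\pp'$ with $b_j^*\ge b(\pp')>\beta$ for all $j$. This contradicts the choice of $\pp_{j+1}$ for large $j$. So $b_j\to\infty$, and $\pp_j$ converges to a pair $\pp=(\gamma,N)$.

For every infinitely large $\lambda$, the closed set $\Sigma_\lambda$ contains all the $\pp_j$, hence also $\pp$. By (F1), $\pp\in\Sigma_\lambda$ for a real $\lambda$. Thus $\pp$ is admissible, and~\eqref{linear} gives $\N(\gamma)=N$.

Finally, $\delta(\frac12\omega\|\delta\Gamma\|^2)=\ip n{\delta\Gamma}$. In Case A,~\eqref{system} and~\eqref{force} therefore give
\[
0=\ip{n+g-f}{\delta\Gamma}=\ip{\nu+\nabla U(\gamma)}{\delta\gamma}.
\]
In Case B they give $0=\ip n{\delta\Gamma}=\ip\nu{\delta\gamma}$, while $U(\gamma)=0$. This proves~\eqref{tangent}.
\end{proof}

\section{A Lipschitz velocity field}

Close to the path, $U$ can be much stiffer than the inertial forces, and its level sets can be very singular. We need a velocity field that is Lipschitz and nevertheless changes $U$ only in proportion to its value. It will come from the following theorem of Brudnyi and Shvartsman~\cite{BS}, in the definable form due to Parusi\'nski and Rainer~\cite[Theorem B and Section 3]{PR}.

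\begin{quote}
\emph{Let a definable map assign an affine subspace of $\R^n$ to each point of a definable pseudometric space. Suppose that on every subset of at most $2^{n+1}$ points it has an $L$-Lipschitz selection. Then it has a definable $C(n)L$-Lipschitz selection on the whole space.}
\end{quote}

Below, $w\in K$ is the deviation from the path, and $\delta=t\,\partial_t$ is taken at fixed $w$.

\begin{proposition}\label{field}
There are constants $C$ and $\Lambda$ with the following property. For every $M$ there are $t_0>0$, convergent Puiseux series $\gamma(t)\in S_t$ and $\nu(t)$ that agree with those of Proposition~\ref{path} up to $O(t^M)$, and a locally Lipschitz map $X(t,w)\in K$, such that the function
\[
\psi(t,w)=U(\gamma+w)-U(\gamma)+\ip\nu w+\Lambda\omega_0|w|^2
\]
and the map $X$ satisfy, for $0<t\le t_0$ and $|w|\le t/2$:
\begin{itemize}
\item[(i)] $\psi\ge\omega_0|w|^2-t^M$ if $\gamma+w\in S$;
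\item[(ii)] $|X|\le C|w|+t^M$, and $|\dot X|\le C|\dot w|+(C|w|+t^M)|\dot t|/t$ almost everywhere along every Lipschitz path $(t,w)$;
\item[(iii)] $|\delta\psi+\nabla\psi\cdot X|\le C|\psi|+t^M$;
\item[(iv)] $|\nabla U(\gamma+w)\cdot(\delta\gamma+X)|\le C\,|U(\gamma+w)|$.
\end{itemize}
\end{proposition}

The essential points are that $C$ does not depend on $M$, and that (iv) has no error term.

\begin{proof}
\emph{Step 1: the choice of $\Lambda$.} Let the formal pair lie in $\Sigma_\lambda$. Consider any sufficiently accurate convergent approximation that also lies in $\Sigma_\lambda$. For small $t$ it satisfies $|d\gamma/dt|\le2$ and $|d\nu/dt|\le C_0\omega_0$, where $C_0$ depends only on the leading terms. It also satisfies~\eqref{tangent} up to an error of arbitrarily high order.

Let $y=\gamma(t)+w\in S$ and $s=|y|$, so that $|s-t|\le|w|$ and $|y-\gamma(s)|\le3|w|$. By~\eqref{contact} at $s$,
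\[
U(y)-U(\gamma(s))+\ip{\nu(t)}{y-\gamma(s)}\ge-C\omega_0|w|^2 .
\]
Integrating~\eqref{tangent} from $t$ to $s$ gives
\[
U(\gamma(s))-U(\gamma(t))+\ip{\nu(t)}{\gamma(s)-\gamma(t)}\ge-C\omega_0|w|^2-t^M .
\]
The sum is (i), with $\Lambda$ depending only on $\lambda$, $\mu$ and $C_0$.

\emph{Step 2: a selection problem.} Regard $\qq=(t,\gamma,\nu)$ as a variable, and let $\xi$ be a second variable of the same dimension. For $w$ in a fixed small ball, put $g_1(\qq,w)=t^2\psi$ and $g_2(\qq,w)=U(\gamma+w)$. At the formal value of $\qq$, both are bounded and Lipschitz in $w$ with real constants. To each $w$ attach three labelled points of $K\times\R^2$,
\[
P_0=(w,g_1,g_2),\qquad P_1=(w,0,g_2),\qquad P_2=(w,g_1,0).
\]
The labelled points form a pseudometric space under the Euclidean distance. To $P_0$ assign the affine space of vectors
\[
\big(X,\ \partial_\qq g_1\,\xi+\nabla g_1\cdot X,\ \partial_\qq g_2\,\xi+\nabla g_2\cdot X\big),
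\]
where $X\in K$ is arbitrary if $w\ne0$, and $X=0$ if $w=0$. To $P_i$, for $i=1,2$, assign the hyperplane on which the $i$-th coordinate of $\R^2$ vanishes.

Take for $\qq$ its formal value, and $\xi=\delta\qq$. By (F3), the map $P\mapsto\delta P$ is then a selection, and it is $L$-Lipschitz for every infinitely large $L$. This map is not definable. However, with $n=\dim K+2$, the statement that every set of at most $2^{n+1}+1$ points has an $L$-Lipschitz selection is a definable condition on $L$. By (F1), it holds for a real $L$.

Increase $L$ so that it also bounds the $g_i$, their Lipschitz constants in $w$, and the single vector assigned to $P_0$ at $w=0$. Let $\Xi$ be the definable set of all $(\qq,\xi)$ for which these properties hold with this $L$. It contains the formal point $(\qq,\delta\qq)$.

Form the disjoint union of the spaces above over the real points of $\Xi$. Place distinct fibres at a fixed distance, larger than the diameter of every fibre. Given at most $2^{n+1}$ points, add the point $P_0$ with $w=0$ in each fibre that they meet, and select fibre by fibre. The selected values are uniformly bounded, so the selection is uniformly Lipschitz. The theorem quoted above therefore applies.

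Let $X(\qq,\xi,w)$ be the first component of the resulting definable selection at $P_0$. It vanishes at $w=0$ and is $C$-Lipschitz in $w$. Comparing the values at $P_0$ and $P_i$, which are at distance $|g_i|$, gives
\begin{equation}\label{log}
|\partial_\qq g_i\,\xi+\nabla g_i\cdot X|\le C|g_i|,\qquad i=1,2 .
\end{equation}

\emph{Step 3: dependence on the parameters.} Among the definable $C^1$ cells in $\Xi$ that contain the formal point, choose one of least dimension. Parametrise it by an open definable set $\mathcal A$, and write $X=X(a,w)$. Let $a_*$ be the parameter of the formal point. By minimality, $a_*$ lies in no nowhere dense definable subset of $\mathcal A$. Call $(a,w)$ \emph{regular} if $X$ is $C^1$ near it. The regular $w$ are dense for all $a$ outside a nowhere dense definable set, and so for $a=a_*$.

We claim that at all regular points $(a_*,w)$, for some real constants $C$ and $b$,
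\begin{equation}\label{timereg}
|\partial_aX\,\delta a_*|\le C|w|,\qquad|\partial_aX|\le t^{-b}.
\end{equation}
By (F3), $\partial_aX\,\delta a_*=\delta(X(a_*,w))-\partial_wX\,\delta w$, which has order at least $\ord w$. The first bound follows by (F1).

Every element of $\LL$ is bounded by a power of $1/t$. For the second bound it is therefore enough to show that the set of real $a$ with $\sup_w|\partial_{a_i}X|=\infty$ has empty interior. Otherwise it contains a segment $a(s)=a^0+se_i$, and there is a definable $w(s)$ such that $(a(s),w(s))$ is regular and $|\partial_{a_i}X|\ge1/s$ there. But $w(s)$ and $X(a(s),w(s))$ are bounded and definable, so their derivatives are $o(1/s)$ as $s\to0$. Since $\partial_wX$ is bounded, this contradicts the chain rule.

\emph{Step 4: real functions.} The following conditions on $(t,a,a')$ are definable: the first coordinate of $\qq(a)$ is $t$; the pair $(\gamma(a),\nu(a)/\omega_0)$ lies in $\Sigma_\lambda$; the regular $w$ are dense; and~\eqref{timereg} holds at $a$, with $a'$ in place of $\delta a_*$. They hold at $(t,a_*,\delta a_*)$. By (F2), they hold along convergent series $a(t),a'(t)$ arbitrarily close to $a_*,\delta a_*$. The corresponding $\qq(t),\xi(t)$ are arbitrarily close to the formal values, by continuity. In particular $\delta a-a'$ and $\delta\qq-\xi$ have arbitrarily high order.

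For each small $t$, the function $X(a(t),w)$ is continuous at a dense set of points $w$, and it is uniformly Lipschitz in $w$. So it is continuous in $(t,w)$. For almost every $w$, only finitely many $t$ are non-regular, and at the other times~\eqref{timereg} bounds the $\delta$-derivative by $C|w|+t^M$. Integrating in $t$ and using continuity, we obtain the corresponding Lipschitz bound for every $w$.

Finally, let $\xi_\gamma$ be the $\gamma$-component of $\xi$, and define
\[
X(t,w)=X(a(t),w)+\xi_\gamma(t)-\delta\gamma(t).
\]
The correction has arbitrarily high order, so (ii) holds. For $i=2$,~\eqref{log} is exactly (iv). For $i=1$ it gives (iii), because $\delta\qq-\xi$ has arbitrarily high order and the derivatives of $g_1$ are bounded by a fixed power of $1/t$.
\end{proof}

\section{Motions near the escape path}

\begin{proof}[Proof of Theorem~\ref{main}(b) in Cases A and B]
Let $M$ be large. Take $\gamma,\nu,X,\psi$ from Proposition~\ref{field}, and truncate the formal series $f$ and $\omega$ to finite sums. We make these approximations so accurate that all the resulting errors, after any loss of a fixed power of $t$, are at most $t^M$ for $t\le t_0$. The constants $C$ below come from Lemma~\ref{coer}, Proposition~\ref{field}, the map $h$ and the leading terms of the series. They do not depend on $M$, provided that $t_0$ is small enough.

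\emph{The data.} Let $\epsilon=1$ in Case A, and let $\epsilon>0$ be small in Case B. Put $\kappa=1/\epsilon$, and rescale time so that $\E$ is replaced by $\kappa\E$ in Definition~\ref{defmotion}. With $\sigma=\sqrt\omega$, define
\begin{gather*}
H(t,w)=h(\gamma+w,\epsilon f),\qquad v(t,w)=\sigma\big(\delta H+D_wH\,X\big),\\
n=\nu-\nabla_yB_\epsilon(\gamma,f)+f .
\end{gather*}
Given $t_1\in(0,t_0)$, let $t(\tau)$ solve $\dot t=\sigma t$ with $t(0)=t_1$, and define $T$ by $t(T)=t_0$. Take the data $H(t_1,0)$ and $v(t_1,0)$. In the original time the velocity is $\sqrt\epsilon\,v(t_1,0)$. These data are arbitrarily small in $\mathcal Y\times\mathcal Y$ if $t_1$ is small and, in Case B, $\epsilon$ is then taken small.

Suppose that a motion with these data satisfies $\|u\|<r_*:=t_0/2$ on $[0,T]$. We work with its approximations $u_j$ and drop the index. From now on $o(1)$ tends to zero, for fixed $t_1$, when $j\to\infty$ and then, in Case B, $\epsilon\to0$. We write $\mathfrak e$ for any quantity bounded by $Ct^M+o(1)$. By~\eqref{system},~\eqref{nu} and continuity in $\epsilon$,
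\begin{equation}\label{accel}
\big\|\sigma\delta(\sigma\delta H)(t,0)-n\big\|\le\mathfrak e .
\end{equation}

\emph{The relative energy.} Put $y=\Pi u$ and $w=y-\gamma(t)$. We work on the maximal interval starting at $\tau=0$ on which $|w|\le t/4$. Evaluate $H$ and $v$ at $(t(\tau),w(\tau))$, and put $z=\dot u-v$. Then
\[
u-H\perp K,\qquad\dot w=\sigma X+\Pi z .
\]
Let $\Psi=\psi+(\kappa-1)U(y)$, and define
\begin{align*}
\mathscr F&=\tfrac12\|z\|^2+\kappa\,\E[u|H]+\Psi,\\
J&=\|z\|^2+\kappa\,\D[u-H]+\omega_0|w|^2+|\psi|+(\kappa-1)U(y).
\end{align*}
The last term of $J$ vanishes in Case A and is non-negative in Case B. For the initial data, $\mathscr F=0$.

In Case A, Proposition~\ref{field}(i) gives $\psi\ge\omega_0|w|^2-\mathfrak e$. In Case B the rescaled energy of the data is bounded as $\epsilon\to0$, because $\E[H(t_1,0)]=O(\epsilon^2)$. By~\eqref{M1} and~\eqref{well}, $U(y)=o(1)$. So $y$ is within $o(1)$ of $S$, and the same inequality follows by continuity. Together with~\eqref{coercive}, this gives
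\begin{equation}\label{lower}
J\le C\mathscr F+\mathfrak e .
\end{equation}

\emph{Its evolution.} By~\eqref{force}, $\mathscr F=\frac12\|\dot u\|^2+\kappa\E[u]+\mathscr G$, where
\[
\mathscr G=-\ip{\dot u}v+\tfrac12\|v\|^2-\kappa\E[H]+\ip f{u-H}+\Psi .
\]
By~\eqref{M1}, the total energy exceeds its initial value by at most $o(1)$. All the terms of $\mathscr G$ except the first are Lipschitz in time.

To treat the first term, note that the left side of~\eqref{M2} is bounded in the dual of $\mathcal C$. It therefore tends to zero uniformly on compact subsets of $\mathcal C$. For fixed $t_1$ and $\epsilon$, the functions $v$ and $\dot v$ are bounded in $\mathcal Y$ uniformly in $j$, so they lie in such a subset. Hence, up to $o(1)$, the increment of $\ip{\dot u}v$ is the integral of $\ip{\dot u}{\dot v}-\kappa\,d\E[u]v$.

Using~\eqref{force} and $\Pi\dot H=\Pi\dot u$, we conclude that $\mathscr F(\tau)\le\int_0^\tau I+o(1)$ for almost every $\tau$, where
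\[
I=\kappa\,d\E[u]v-\ip z{\dot v}-\ip{g-f}{\dot u}+\ip{\dot f}{u-H}+\dot\Psi .
\]
The identity $\kappa\,d\E[H(t,w)]\varphi=-\ip{f(t)}\varphi$ holds for all $(t,w)$ and all $\varphi\perp K$. Differentiate it along $\sigma(\delta+X\cdot\nabla_w)$ and take $\varphi=u-H$. This gives
\[
\ip{\dot f}{u-H}=-\kappa\,d^2\E[H](u-H,v).
\]
Also $\ip{g-f}{\dot u}=\kappa\,d\E[H]v+\ip{g-f}z$. Therefore
\begin{equation}\label{three}
\begin{split}
I={}&\kappa\Big(d\E[u]v-d\E[H]v-d^2\E[H](u-H,v)\Big)\\
&+\sigma\big(\delta\Psi+\nabla\Psi\cdot X\big)+\ip{\nabla\Psi-g+f-\dot v}z .
\end{split}
\end{equation}

The first term is at most $C\sigma J$, by~\eqref{flux} and $\|v\|_{C^1}\le C\sigma$. The second is at most $C\sigma J+\sigma\mathfrak e$, by Proposition~\ref{field}(iii) and (iv). In the third, the stiff force $\kappa\nabla U$ cancels:
\[
\nabla\Psi-g+f=\nu-\nabla_yB_\epsilon(y,f)+f+2\Lambda\omega_0w=n+O(\omega_0|w|).
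\]
The derivatives of $H$ with respect to $\delta$ and $w$, up to order three, are bounded in $\mathcal Y$. Moreover $|\delta\sigma|\le C\sigma$, and $\sigma^2$ is comparable to $\omega_0$. Differentiating the definition of $v$ and using Proposition~\ref{field}(ii) and~\eqref{accel}, we get
\[
\|\dot v-n\|\le C\sigma|\dot w|+C\sigma^2|w|+\mathfrak e\le C\sigma\big(\|z\|+\sigma|w|\big)+\mathfrak e .
\]
So the third term of~\eqref{three} is also at most $C\sigma J+\sigma\mathfrak e$.

\emph{Conclusion.} Since $\sigma\,d\tau=dt/t$, these bounds and~\eqref{lower} give, for almost every $t$,
\[
J(t)\le C_2t^M+o(1)+C_2\int_{t_1}^tJ(s)\,\frac{ds}s ,
\]
where $C_2$ is independent of $M$, $t_1$ and $\epsilon$. Fix $M>\max(C_2,\mu)+1$. Gronwall's inequality gives
\[
\omega_0|w|^2\le J\le C_3t^M+o(1),
\]
with $C_3$ independent of $t_1$. Decrease $t_0$, independently of $t_1$, so that $C_3t^M\le\omega_0t^2/128$ for $t\le t_0$. For $\epsilon$ small in Case B, and $j$ large, we then have $|w|\le t/8$. Hence the interval under consideration is all of $[0,T]$.

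It follows that $\|u_j(T)\|\ge|y(T)|\ge7t_0/8$ for large $j$. This contradicts $\|u(T)\|<t_0/2$. Since $t_1$ was arbitrary, the proof is complete.
\end{proof}

\section{Application}

\subsection{One-dimensional functionals}

The functionals studied in~\cite{LG} are
\[
\E[\theta]=\int_a^b\Big(\tfrac12(\theta'-A)^2-V(\theta)\Big)ds ,
\]
with fixed or free ends. With uniform inertia for $\theta$, the equation of motion is $\ddot\theta=\theta''+V_\theta(\theta)$.

\begin{corollary}
Let $V$ be analytic, with $|V|+|V_\theta|\le C(1+\theta^2)$. A stationary function is Lyapunov stable if and only if it is a strict local minimiser. The same holds when $\theta$ is vector-valued.
\end{corollary}

Indeed, (H3) holds by Proposition~\ref{garding}. The phase-plane criteria of~\cite{LG} thus describe this dynamics, and the borderline case left aside there is decided as well. For scalar $\theta$ the kernel of a semidefinite second variation has dimension one. The equilibrium is then stable exactly when $U=cy^l+\dots$ with $l$ even and $c>0$.

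For vector-valued $\theta$ there is no such simplification. Take free ends, $A=0$ and $V=O(|\theta|^3)$. Then $K$ consists of the constants, $h(y,0)=y$, and $U$ is a multiple of $-V$. So every analytic singularity without quadratic part occurs as a reduced energy.

The same example shows that analyticity is needed. Take Painlev\'e's potential $V=-e^{-1/\theta^2}\cos(1/\theta)$. The bound~\eqref{well} uses only smoothness, and it provides energy barriers at $y=\pm1/(2\pi l)$ for all large integers $l$. So $\theta=0$ is stable, although it is not a local minimiser.

\subsection{Three-dimensional bodies}

Let the stored energy $W_0(F)$ be analytic, strongly quasiconvex and of growth (H1), and prescribe the displacement on the whole boundary. A frame-indifferent, non-convex example with $p=6$ is
\[
W_0(F)=c_1|F|^2+c_2|F|^6+(\det F-c_3)^2,\qquad c_1,c_2>0 .
\]
By Proposition~\ref{garding}, Theorem~\ref{main} applies to every smooth equilibrium under smooth dead loads, however large the strain. We record three consequences, all valid under (H1)--(H3).

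\begin{corollary}
\begin{itemize}
\item[(a)] At a buckling load of any multiplicity, the equilibrium is dynamically stable if and only if Koiter's reduced energy $U$ has a strict local minimum.
\item[(b)] A stable equilibrium is isolated among the equilibria in $C^1$.
\item[(c)] A strict local minimiser in $C^1$ is a strict local minimiser in $L^2$, even when the second variation is degenerate.
\end{itemize}
\end{corollary}
\begin{proof}
Statements (a) and (c) follow from Theorem~\ref{main} and~\eqref{well}. For (b), let $u$ be an equilibrium that is small in $C^1$, and put $H=h(\Pi u,0)$. Then $(d\E[u]-d\E[H])(u-H)=0$. Since $Q$ is coercive on $K^\perp$, we get $u=H$. So $\Pi u$ is a critical point of $U$. An analytic function is constant on its critical set near $0$, and the minimum of $U$ is strict. Hence $\Pi u=0$ and $u=0$.
\end{proof}

\section{Conclusion}

For analytic stored energies satisfying (H1) and (H3), a smooth equilibrium is dynamically stable exactly when it is a strict local minimiser. Static methods, such as the geometric conditions of~\cite{LG} or Koiter's expansions, therefore decide the dynamical question in the degenerate cases too. The proof uses only the balance of momentum and the energy inequality, so it does not depend on any rule for selecting weak solutions.

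Some problems remain outside its scope. Hypothesis (H1) excludes energies that become infinite as $\det F\to0$. For non-convex materials with a free boundary, (H3) is an assumption, which we have not derived from quasiconvexity at the boundary. Finally, we have not treated constraints such as incompressibility or inextensibility, nor boundaries on which the fixed and free parts meet.

\appendix

\section{The G\aa rding inequality and the existence of motions}\label{appA}

Inequalities of the following kind are known, see for instance~\cite{KS}. We include a proof in our setting.

\begin{proposition}\label{garding}
Before subtracting the equilibrium $\bar u$, let $W=W_0(\nabla u)+G(x,u)$, where both terms satisfy (H1) and (H2) about $\bar u$. Put $\upsilon(\xi)=|\xi|^2+|\xi|^p$ and
\[
R_x(\xi)=W_0(\nabla\bar u(x)+\xi)-W_0(\nabla\bar u(x))-DW_0(\nabla\bar u(x))\,\xi .
\]
Then (H3) holds in each of the following cases:
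\begin{itemize}
\item[(a)] $R_x(\xi)\ge c\,\upsilon(\xi)$ for all $x$ and $\xi$ (strong convexity);
\item[(b)] $\partial_D\Omega=\partial\Omega$, and $\int R_{x_0}(\nabla\varphi)\ge c\int\upsilon(\nabla\varphi)$ for all $x_0\in\overline\Omega$ and all compactly supported $\varphi\in W^{1,p}(\R^d)$ (strong quasiconvexity).
\end{itemize}
\end{proposition}
\begin{proof}
Since the first variation vanishes, $\E[\varphi]\ge\int R_x(\nabla\varphi)-C\int\upsilon(\varphi)$. By compactness of $W^{1,p}\subset L^p$, for every $\alpha>0$ and $\|\varphi\|\le1$,
\[
\int\upsilon(\varphi)\le\alpha\int\upsilon(\nabla\varphi)+C_\alpha\|\varphi\|^2 .
\]
This settles (a).

For (b), as in~\eqref{shift} we have $|R_x|\le C\upsilon$ and $|R_x-R_{x'}|\le C|x-x'|\,\upsilon$. Extend $\varphi$ by zero and tile $\R^d$ by cubes of side $s$. Let $Z$ be the union of the layers of width $\theta s$ along their faces. Averaging over translations of the tiling, we can arrange that $\int_Z\upsilon(\nabla\varphi)\le C\theta\int\upsilon(\nabla\varphi)$. In each cube meeting $\Omega$, choose a point $x_i\in\Omega$ and a cut-off function $\chi_i$ equal to $1$ off $Z$. Then
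\[
\sum_i\int R_{x_i}(\nabla(\chi_i\varphi))\ge c\,(1-C\theta)\int\upsilon(\nabla\varphi).
\]
The left side differs from $\int R_x(\nabla\varphi)$ by at most $C(s+\theta)\int\upsilon(\nabla\varphi)+C_{s,\theta}\int\upsilon(\varphi)$. Choose $s$ and $\theta$ small, and then $\alpha$.
\end{proof}

To construct motions, let $\|u^0\|<r_0/2$ and $T>0$. Take increasing finite-dimensional subspaces whose union is dense in $\mathcal C$, and approximate the data in $\mathcal X\times L^2$. Newton's equations restricted to each subspace have a solution $u_j$, by Peano's theorem, and conserve energy. By (H3), $u_j$ and $\dot u_j$ are bounded in $\mathcal X$ and $L^2$ as long as $\|u_j\|\le r_0$. Condition~\eqref{M2} holds on the union of the subspaces, and on $\mathcal C$ by density. By the Arzel\`a--Ascoli theorem, a subsequence converges to a motion on an interval $[0,T']$, where either $T'=T$ or $\|u(T')\|\ge r_0/2$.

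\section{Linearisation of a definable set along a sequence}\label{appB}

\begin{lemma}\label{flat}
Let $\Sigma\subset\LL^n$ be closed and definable with parameters. Let $\pp_j\in\Sigma$ satisfy $\pp_{j+1}-\pp_j=O(t^{b_j})$, where $b_j$ increases strictly to $\beta<\infty$. Then there are $\qq\in\LL^n$ and a real linear subspace $T$ such that $\dist(\pp_j-\qq,T)=O(t^{b_j})$ for large $j$. Moreover, every vector of $T$ is the constant term of a tangent vector, of non-negative order, to a definable $C^1$ manifold contained in $\Sigma$.
\end{lemma}
\begin{proof}
Call a set $Y\subset\Sigma$, definable with parameters, \emph{close} if $\dist(\pp_j,Y)=O(t^{b_j})$ for all $j$. It is enough that this hold for infinitely many $j$. So if a finite union is close, one of its members is close. Choose a close set $Y$ of least dimension. If it is finite, we may take it to be a point $\qq$, and $T=\{0\}$.

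Otherwise, partition $Y$ according to the largest Pl\"ucker coordinate of its tangent space, and apply cell decomposition. After permuting the coordinates, we may assume that $Y$ is the graph of a $C^3$ map $\phi$ on an open set $O$, that $|D\phi|$ is bounded by a real constant, and that every second and third partial derivative of every component of $\phi$ has constant sign.

We now use the argument familiar from Yomdin--Gromov parametrisations. For each component, $|\partial_i\partial_l\phi|$ is monotone in $x_i$. Integrating in the direction in which it increases, and using the bound on $D\phi$, we get
\[
|D^2\phi(x)|\le C/\dist(x,\partial O).
\]

The frontier of $Y$ lies in $\Sigma$ and has smaller dimension, so it is not close. Hence there is $b'<\beta$ such that its distance to $\pp_j$ has order at most $b'$ for all large $j$. Choose $x_j\in O$ with $(x_j,\phi(x_j))-\pp_j=O(t^{b_j})$. Since $\phi$ is Lipschitz along segments in $O$, the distance from $x_j$ to $\partial O$ also has order at most $b'$ for large $j$.

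Fix a large $j_0$ with $b_{j_0}>b'$. On the set of points $x=x_{j_0}+O(t^{b_{j_0}})$ we have $D^2\phi=O(t^{-b'})$. So on this set $D\phi=\Phi+O(t^{\eta'})$, for a real matrix $\Phi$ and some $\eta'>0$. Choose $i\ge j_0$ with $b_i+\eta'>\beta$. For $j\ge i$,
\[
\phi(x_j)-\phi(x_i)-\Phi(x_j-x_i)=O(t^{b_i+\eta'})=O(t^\beta).
\]
Take $\qq=(x_i,\phi(x_i))$, and let $T$ be the graph of $\Phi$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} J.~M. Ball, Some open problems in elasticity, in \emph{Geometry, Mechanics, and Dynamics}, Springer, 2002, 3--59.
\bibitem{BM} J.~M. Ball and J.~E. Marsden, Quasiconvexity at the boundary, positivity of the second variation and elastic stability, \emph{Arch. Rational Mech. Anal.} 86 (1984), 251--277.
\bibitem{BS} Yu. Brudnyi and P. Shvartsman, Whitney's extension problem for multivariate $C^{1,\omega}$-functions, \emph{Trans. Amer. Math. Soc.} 353 (2001), 2487--2512.
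\bibitem{BP} J.~M. Burgos and M. Paternain, On the Lagrange--Dirichlet converse in dimension three, arXiv:2208.01139.
\bibitem{CP} A. Comech and D. Pelinovsky, Purely nonlinear instability of standing waves with minimal energy, \emph{Comm. Pure Appl. Math.} 56 (2003), 1565--1607.
\bibitem{Da} C.~M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Rational Mech. Anal.} 70 (1979), 167--179.
\bibitem{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.
\bibitem{DMM} L. van den Dries, A. Macintyre and D. Marker, The elementary theory of restricted analytic fields with exponentiation, \emph{Ann. of Math.} 140 (1994), 183--205.
\bibitem{GM} Y. Grabovsky and T. Mengesha, Sufficient conditions for strong local minima: the case of $C^1$ extremals, \emph{Trans. Amer. Math. Soc.} 361 (2009), 1495--1541.
\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000), 1067--1091.
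\bibitem{KW} R.~J. Knops and E.~W. Wilkes, Theory of elastic stability, in \emph{Handbuch der Physik} VIa/3, Springer, 1973.
\bibitem{Ko} W.~T. Koiter, \emph{On the Stability of Elastic Equilibrium}, thesis, Delft, 1945.
\bibitem{KS} K. Koumatos and S. Spirito, Quasiconvex elastodynamics: weak-strong uniqueness for measure-valued solutions, \emph{Comm. Pure Appl. Math.} 72 (2019), 1288--1320.
\bibitem{KF} V.~V. Kozlov and S.~D. Furta, \emph{Asymptotic Solutions of Strongly Nonlinear Systems of Differential Equations}, Springer, 2013.
\bibitem{LP} M. Laloy and K. Peiffer, On the instability of equilibrium when the potential has a non-strict local minimum, \emph{Arch. Rational Mech. Anal.} 78 (1982), 213--222.
\bibitem{LG} T. Lessinnes and A. Goriely, Geometric conditions for the positive definiteness of the second variation in one-dimensional problems, \emph{Nonlinearity} 30 (2017), 2023--2062; arXiv:1604.02558.
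\bibitem{Mc} W. McLean, \emph{Strongly Elliptic Systems and Boundary Integral Equations}, Cambridge University Press, 2000.
\bibitem{Mo} T. Mostowski, Lipschitz equisingularity, \emph{Dissertationes Math.} 243 (1985).
\bibitem{Pa} V.~P. Palamodov, On inversion of the Lagrange--Dirichlet theorem and instability of conservative systems, \emph{Russian Math. Surveys} 75 (2020), 495--508.
\bibitem{PR} A. Parusi\'nski and A. Rainer, Definable Lipschitz selections for affine-set valued maps, arXiv:2306.09155.
\bibitem{Qu} P. Quittner, Necessary and sufficient conditions for one-dimensional variational problems with applications to elasticity, arXiv:2205.08765.
\bibitem{Res} Resolution of the converse Lagrange--Dirichlet conjecture: stability classification for locally definable potentials, preprint, arXiv:2612.37970.
\bibitem{RU} H. Rubin and P. Ungar, Motion under a strong constraining force, \emph{Comm. Pure Appl. Math.} 10 (1957), 65--87.
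\bibitem{Yu} X. Yuan, Zero-energy asymptotic motions and Arnold's instability problem, arXiv:2611.19880.
\end{thebibliography}

\end{document}
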